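\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Condition}{Condition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Definition}[Theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sw}{\mathsf{w}}
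\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\E}{\mathrm{e}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\scpro}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[The Adiabatic Limit with Singular Fibres]{The Adiabatic Limit of K\"ahler Manifolds\\ with Singular Fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Hodge Laplacian of a compact K\"ahler manifold $M$ in the adiabatic limit defined by an arbitrary holomorphic map $M\to B$, whose fibres may be singular and of varying dimension. If lengths in the base are stretched by $\eps^{-1}$, all positive eigenvalues, on forms of every degree, are at least $c\,\eps^2|\log\eps|^{-C}$. The power of $\eps$ is optimal. We deduce this from a comparison theorem without any assumption on curvature or topology: if two K\"ahler forms satisfy $\kappa^{-1}\omega_+\leq\omega_-\leq\omega_+$, the spectral gap of $\omega_-$ is at least $(2+\log\kappa)^{-C}$ times that of $\omega_+$, where $C$ depends only on the dimension. Both results hold with coefficients in any semisimple flat bundle.
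\end{abstract}

\maketitle

\section{Introduction}

In an adiabatic limit one is given a map $\pi{:}\,M\to B$ of Riemannian manifolds and stretches $M$ by a factor $\eps^{-1}$ in the directions seen by $\pi$. If $\pi$ is a fibre bundle of closed manifolds, the Hodge Laplacian then has infinitely many eigenvalues of order $\eps^2$. It may also have finitely many positive eigenvalues that are much smaller. By the work of Mazzeo and Melrose~\cite{MM}, Dai~\cite{Dai} and Forman~\cite{Forman}, these are of topological origin: for $r\geq2$, eigenvalues of order $\eps^{2r}$ occur exactly when the differential $d_r$ of the Leray spectral sequence is non-zero. This picture was extended to Riemannian foliations by \'Alvarez L\'opez and Kordyukov~\cite{AK} and to collapse with bounded curvature by Lott~\cite{Lott}. Haag and Lampart~\cite{HL} constructed effective operators on the base that describe such eigenvalues to any order in $\eps$.

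All of these results depend on the regularity of the fibration. In~\cite{HL} this enters through uniform local trivialisations and a gap in the spectra of the fibre Laplacians. The fibrations of complex geometry, such as Lefschetz pencils, elliptic fibrations and resolutions of singularities, usually have neither property. Their topology is nevertheless very rigid. The Leray spectral sequence of a holomorphic submersion of compact K\"ahler manifolds degenerates at $E_2$, by the theorem of Blanchard and Deligne~\cite{Blanchard,Deligne}, and the decomposition theorem~\cite{BBD,Saito} extends this, in a suitable form, to maps with arbitrary singular fibres. For submersions, degeneration means that there are no positive eigenvalues below the scale $\eps^2$. In this paper we prove the corresponding spectral statement, up to a power of $\log\eps$, for every holomorphic map.

For singular maps, earlier results concern special degrees. On functions, a bound without logarithms follows from the Sobolev inequalities of Guo, Phong, Song and Sturm~\cite{GPSS}. For generically finite maps, Bei~\cite{Bei} proved convergence of the spectrum on sections of the canonical bundle. In general degree, the only estimate we know of comes from Dodziuk's comparison of quasi-isometric metrics~\cite{Dodziuk}, and gives a power of $\eps$ that grows with the dimension. A different problem arises when the complex structure degenerates. There, logarithmically small eigenvalues occur already for functions, see Cao~\cite{Cao}.

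We now fix the setting. Let $M$ be a compact, connected K\"ahler manifold of complex dimension $n\geq1$ and $\cE\to M$ a complex vector bundle with a flat connection $D$ and a Hermitian metric. Write $D=\nabla^\cE+\psi$, with a metric connection $\nabla^\cE$ and a one-form $\psi$ with self-adjoint values, and set
\[
\partial:=(\nabla^\cE)^{1,0}+\psi^{0,1},\qquad \bar\partial:=(\nabla^\cE)^{0,1}+\psi^{1,0}.
\]

\begin{Condition}\label{cond:harm}
The metric of $\cE$ is pluriharmonic, that is, $\bar\partial^2=0$.
\end{Condition}

This condition does not involve a K\"ahler form. It holds for the trivial bundle, where $\partial$ and $\bar\partial$ have their usual meaning, and whenever $D$ is unitary. Every semisimple flat bundle carries such a metric, see Corlette~\cite{Corlette} and Simpson~\cite[Sect.~1]{Simpson}. For a K\"ahler form $\omega$ we denote by
\[
0<\lambda_1(\omega)\leq\lambda_2(\omega)\leq\dots
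\]
the positive eigenvalues, with multiplicity, of $DD^*+D^*D$ on $\cE$-valued forms of all degrees.

Our approach makes no reference to the fibres. We interpolate between two metrics by $\omega_\tau=\omega+\E^\tau\theta$ and treat $\tau$ as an additional space variable. The positive spectrum is carried by the $\partial\bar\partial$-exact forms. On this space, multiplication by $\E^\tau\theta$ generates a bounded solution of Nahm's equations, and the Green operator is a supersolution for an associated Laplacian (Section~\ref{sect:lef}). If this solution were zero, the Green operator would be a concave function of $\E^\tau$, which is the estimate we are after. In general, we correct its logarithm to an approximate subsolution and apply a maximum principle (Section~\ref{sect:sub}).

Several ingredients have a history. The use of the Lefschetz operator to exclude higher differentials is the idea of~\cite{Blanchard,Deligne}. Hard Lefschetz and Hodge--Riemann relations for $\partial\bar\partial$-exact forms are known from Arakelov theory, see K\"unnemann~\cite{Kunnemann}. In finite dimensions, the relevant form of Nahm's equations appears in the work of Schmid~\cite{Schmid} and Kronheimer~\cite{Kronheimer}. Our formula for the Green operator is modelled on an identity from the ADHM construction of instantons~\cite{CG}, and the corrector is built with a Bochner argument in the spirit of Bakry and \'Emery~\cite{BE}. We prove all that we need of these.

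\subsection{Main Results}

Condition~\ref{cond:harm} is assumed throughout. Our main theorem states that shrinking a K\"ahler metric, however unevenly, can hardly lower its eigenvalues.

\begin{Theorem}\label{thm:main}
For every $n$ there is a constant $C=C(n)$ with the following property. If $\kappa\geq1$ and $\omega_\pm$ are K\"ahler forms on $M$ with $\kappa^{-1}\omega_+\leq\omega_-\leq\omega_+$, then
\[
\prod_{i=1}^j\lambda_i(\omega_-)\geq(2+\log\kappa)^{-Cj}\prod_{i=1}^j\lambda_i(\omega_+)
\]
for all $j\in\NN$. In particular, $\lambda_1(\omega_-)\geq(2+\log\kappa)^{-C}\lambda_1(\omega_+)$.
\end{Theorem}

The constant is independent of $M$, of $\cE$ and its rank, and of the K\"ahler classes. No derivatives of the metrics enter. In the adiabatic limit we obtain the following.

\begin{Corollary}\label{cor:adiabatic}
Let $\omega$ be a K\"ahler form on $M$, let $\theta$ be a smooth, closed, semi-positive $(1,1)$-form and set $\omega^\eps:=\eps^{-2}\theta+\omega$. There is $c>0$ such that
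\[
\lambda_j(\omega^\eps)\geq c\,j^{1/n}\,\eps^2\,|\log\eps|^{-C(n)}
\]
for all $j\in\NN$ and $0<\eps\leq\frac12$. If $\cE$ is trivial and $\theta=\pi^*\omega_B$, for a non-constant holomorphic map $\pi$ to a K\"ahler manifold $(B,\omega_B)$, then also $\lambda_j(\omega^\eps)\leq C_j\eps^2$. Hence, in this case, $\lambda_j(\omega^\eps)=\eps^{2+o(1)}$ for every $j$.
\end{Corollary}

Thus a normalised form $\alpha$ with $\norm{D\alpha}+\norm{D^*\alpha}=\cO(\eps^r)$, for some $r>1$, lies within $\cO(\eps^{r-1}|\log\eps|^C)$ of a harmonic form, where all norms are those of $\omega^\eps$. This is an analytic form of degeneration at $E_2$ that is meaningful for any map. Where a spectral description of the Leray sequence is available, it gives degeneration in the usual sense.

\begin{Corollary}\label{cor:foliation}
Let $\cF$ be a holomorphic foliation of $M$ whose tangent bundle is the kernel of a closed, semi-positive $(1,1)$-form. Then the differentiable spectral sequence of $\cF$ degenerates at $E_2$.
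\end{Corollary}

For the fibres of a submersion, this is the theorem of Blanchard and Deligne.

\begin{Example}
Let $\pi$ be a Lefschetz fibration of a surface over a curve, given by $z_1^2+z_2^2$ near a critical point. The curvature of $\omega^\eps$ at this point is of order $\eps^{-2}$ and the fibres pinch off, so the hypotheses of~\cite{HL} fail. Corollary~\ref{cor:adiabatic} applies nonetheless. It applies equally to a resolution $M\to Y\subset\mathbb{CP}^N$ of any projective variety. There, $\eps^2\omega^\eps$ converges to the pull-back of the Fubini--Study metric and has a spectral gap of at least $c|\log\eps|^{-C}$ in all degrees.

The K\"ahler condition cannot be dropped. On the Hopf surface $S^1\times S^3\to\mathbb{CP}^1$, with the standard Hermitian metric stretched along the base, the contact form of $S^3$ is an eigenform whose eigenvalue is a positive multiple of $\eps^4$.
\end{Example}

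We do not know whether the logarithm in Theorem~\ref{thm:main} or Corollary~\ref{cor:adiabatic} can be removed. Nor do we identify an effective operator on the base, which would be the next step towards a theory as precise as that for fibre bundles.

\section{Lefschetz families}\label{sect:lef}

In this section $\omega$ is a K\"ahler form, $\theta$ is a closed, semi-positive $(1,1)$-form and
\[
\omega_\tau:=\omega+\E^\tau\theta,\qquad \tau\in\RR .
\]
Let $\Omega$ be the space of smooth $\cE$-valued forms. We mostly suppress the dependence on $\tau$ and denote $\tau$-derivatives by a dot. All operators below are smooth families of pseudo-differential operators, and identities between them are understood on smooth forms.

\begin{Definition}
Let $\cV\subset\Omega$ be a fixed subspace, graded by an operator $H$ with finitely many integer eigenvalues. A \emph{Lefschetz family} on $\cV$ consists of smooth families of scalar products $\scpro{\cdot}{\cdot}$ and operators $L$ such that, with $\Lambda:=L^*$ and $N:=\dot L$,
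\[
[H,L]=2L,\qquad[L,\Lambda]=H,\qquad\dot N=N,\qquad[N,L]=0 .
\]
Set $K:=[N,\Lambda]$ and $\bar N:=\frac12[\Lambda,K]$. The family is \emph{polarised} if
\[
N^*=\bar N\qquad\text{and}\qquad\tfrac{\dd}{\dd\tau}\scpro xy=-\scpro{Kx}{y}\quad\text{for all }x,y\in\cV .
\]
\end{Definition}

The triple $(L,H,\Lambda)$ acts on operators by commutators. This is a representation of $\mathfrak{sl}_2$ with finitely many weights, in which $N$ is a highest weight vector of weight two. The linear map
\begin{equation}\label{eq:triplet}
(L,H,\Lambda)\mapsto(N,K,\bar N)
\end{equation}
is therefore equivariant. In particular $[L,K]=-2N$, $[L,\bar N]=K$ and $[\Lambda,\bar N]=0$, and the Weyl element $\sw:=\exp(L)\exp(-\Lambda)\exp(L)$ satisfies $\sw^{-1}N\sw=-\bar N$. If $N^*=\bar N$, then $K^*=[L,\bar N]=K$. Differentiating $[L,\Lambda]=H$ gives $[L,\dot\Lambda+\bar N]=0$. As $\ad L$ is injective on weight $-2$, we have
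\begin{equation}\label{eq:Lambdadot}
\dot\Lambda=-\bar N .
\end{equation}

\begin{Lemma}\label{lem:pol}
A Lefschetz family is polarised if and only if the pairing $\cB(x,y):=\scpro{x}{\sw^{-1}y}$ is independent of $\tau$ and satisfies $\cB(Nx,y)=-\cB(x,Ny)$.
\end{Lemma}

\begin{proof}
Since $N$ commutes with $L$ and $\bar N$ with $\Lambda$, Equation~\eqref{eq:Lambdadot} yields
\[
\sw^{-1}\dot\sw=\sw^{-1}N\sw+\exp(-L)\bar N\exp(L)+N=-\bar N+(\bar N-K-N)+N=-K .
\]
From $\scpro xy=\cB(x,\sw y)$ we thus obtain
\begin{align*}
\scpro{Nx}{y}-\scpro{x}{\bar Ny}&=\cB(Nx,\sw y)+\cB(x,N\sw y),\\
\tfrac{\dd}{\dd\tau}\scpro xy+\scpro{x}{Ky}&=\dot\cB(x,\sw y).
\end{align*}
The claim follows, because $K$ is self-adjoint once $N^*=\bar N$.
\end{proof}

For a polarised family we define the skew-adjoint operators
\[
A_1:=-\tfrac\I2(N+N^*),\qquad A_2:=-\tfrac12(N-N^*),\qquad A_3:=-\tfrac\I2K,
\]
and $J_1,J_2,J_3$ by the same formulas with $(L,H)$ in place of $(N,K)$. If $X$ is a family of maps between two polarised families, $[K,X]$ stands for $KX-XK$, with each $K$ taken on the appropriate space, and likewise for the other operators. We set
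\[
\nabla_0X:=X':=\dot X-\tfrac12[K,X],\qquad\nabla_aX:=[A_a,X],\qquad\cD:=\sum_{\mu=0}^3\nabla_\mu^2-\nabla_0 .
\]
Latin indices $a,b,c$ run from $1$ to $3$ and Greek indices from $0$ to $3$. The $\nabla_\mu$ are derivations that commute with taking adjoints. For $\nabla_0$ this holds because $\dot x-\frac12Kx$ is a metric connection. Consequently,
\begin{equation}\label{eq:Leibniz}
\cD(XY)=(\cD X)Y+X\,\cD Y+2\sum_\mu\nabla_\mu X\,\nabla_\mu Y .
\end{equation}

\begin{Lemma}\label{lem:Nahm}
In a polarised family, for every cyclic permutation $(a,b,c)$ of $(1,2,3)$,
\begin{equation}\label{eq:Nahm}
\begin{gathered}
J_a'=0,\qquad[J_a,J_b]=J_c,\qquad[J_a,A_a]=0,\qquad[J_a,A_b]=[A_a,J_b]=A_c,\\
A_a'=A_a-[A_b,A_c].
\end{gathered}
\end{equation}
\end{Lemma}

\begin{proof}
We have $L'=N-\frac12[K,L]=0$ and $H'=0$, so $J_a'=0$. The commutators with $J_a$ express the relations of $\mathfrak{sl}_2$ and the equivariance of~\eqref{eq:triplet}. By~\eqref{eq:Lambdadot},
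\begin{equation}\label{eq:NK}
N'=N-\tfrac12[K,N],\qquad K'=K-[N,N^*].
\end{equation}
The last line of~\eqref{eq:Nahm} consists of these equations and the adjoint of the first.
\end{proof}

The first example of a polarised family is $\Omega$ itself.

\begin{Lemma}\label{lem:Omega}
The $L^2$-products of $\omega_\tau$, with $L=\omega_\tau\wedge$ and $H=\deg-\,n$, form a polarised family on $\Omega$. The operators $L$, $N$ and $K$ have norm at most $n$.
\end{Lemma}

\begin{proof}
At a point, diagonalise $\E^\tau\theta$ with respect to $\omega_\tau$, with eigenvalues $\nu_k\in[0,1]$. The exterior algebra is a tensor product of $n$ factors, which carry commuting triples $(L_k,H_k,\Lambda_k)$ with sum $(L,H,\Lambda)$. We have $N=\sum\nu_kL_k$, hence $K=\sum\nu_kH_k$ and $\bar N=\sum\nu_k\Lambda_k=N^*$. Multiplying the metric of the $k$-th factor by $t$ changes the Hermitian form $|x|^2\,\mathrm{vol}$ by the operator $t^{-H_k}$. This gives the derivative of the scalar product.
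\end{proof}

From now on $\scpro\cdot\cdot$, $\norm\cdot$ and $L,\Lambda,H$ refer to this family. To construct the second one, we use the K\"ahler identities, which under Condition~\ref{cond:harm} read (see~\cite[Sect.~2]{Simpson})
\begin{equation}\label{eq:Kahler}
[L,\bar\partial^*]=-\I\partial,\qquad[L,\partial^*]=\I\bar\partial,\qquad
\{\partial,\partial^*\}=\{\bar\partial,\bar\partial^*\}=\Box,
\end{equation}
where $2\Box=DD^*+D^*D$. All other anti-commutators among $\partial,\bar\partial$ and their adjoints vanish, and $L$, $N$ commute with $\partial$, $\bar\partial$. Let $G$ be the Green operator of $\Box$, equal to zero on harmonic forms. The dimension of $\ker\Box$ is constant by Hodge theory, so $G$ is a smooth family of bounded operators between the Sobolev spaces $W^s$ and $W^{s+2}$, for all $s$. Define
\[
E:=\I\partial\bar\partial,\qquad\cW:=E\Omega,\qquad\se:=-GE,\qquad\sff:=\se^* .
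\]
The space $\cW$ does not depend on $\tau$.

On an eigenspace of $\Box$ with eigenvalue $\mu>0$, the operators $\mu^{-1/2}\partial$ and $\mu^{-1/2}\bar\partial$ satisfy the canonical anti-commutation relations. The commuting projections $G\partial\partial^*$ and $G\bar\partial\bar\partial^*$ thus split it into four orthogonal subspaces of equal dimension. One of these is its intersection with $\cW$ and another is its intersection with $E^*\Omega$. The operator $\se$ maps the latter isometrically onto the former and vanishes on the other three. This has three consequences:
\begin{itemize}
\item The $\lambda_i(\omega_\tau)$ are twice the eigenvalues of $\Box|_\cW$, each repeated four times.
\item $(\se,[\se,\sff],\sff)$ is an $\mathfrak{sl}_2$-triple, and $\cW$ is its space of weight one.
\item For $x\in\cW$ we have
\begin{equation}\label{eq:quot}
\norm{Gx}=\min\{\norm\alpha:\alpha\in\Omega,\ E\alpha=x\}.
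\end{equation}
\end{itemize}

\begin{Proposition}\label{prop:W}
The scalar products $(x,y):=\scpro{Gx}{y}$, with $L|_\cW$ and the grading $H-1$, form a polarised family on $\cW$. Its operators $A_a$, $J_a$ are bounded by a constant depending only on $n$, in each of the norms $\norm{x}_k:=\norm{G^{k/2}x}$, $k=0,1,2$.
\end{Proposition}

\begin{proof}
The anti-commutation relations give $[\se,\bar\partial^*]=-\I\partial$ and $[\se,\partial^*]=\I\bar\partial$. By~\eqref{eq:Kahler}, $\hat L:=L-\se$ therefore commutes with $\partial,\bar\partial,\partial^*,\bar\partial^*$, and so does $\hat\Lambda:=\Lambda-\sff$. Both then commute with $G$, $\se$ and $\sff$. Hence $(L,H,\Lambda)$ is the sum of the commuting triples $(\se,[\se,\sff],\sff)$ and $(\hat L,H-[\se,\sff],\hat\Lambda)$. The second triple preserves $\cW$ and restricts to $(L,H-1,\hat\Lambda)$. Since $\hat\Lambda$ is also the adjoint of $L|_\cW$ for $(\cdot,\cdot)$, and $N$ preserves $\cW$, we have a Lefschetz family.

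The Weyl element of $\Omega$ factorises as $\sw=\sw_\se\hat\sw$, and $\sw_\se^{-1}y=\sff y$ for $y\in\cW$. Let $\cB$ be the pairing of Lemma~\ref{lem:pol} on $\Omega$. For $\alpha\in\Omega$ and $y\in\cW$,
\[
(E\alpha,\hat\sw^{-1}y)=-\scpro{\se\alpha}{\hat\sw^{-1}y}=-\scpro{\alpha}{\sff\hat\sw^{-1}y}=-\scpro{\alpha}{\sw^{-1}y}=-\cB(\alpha,y).
\]
By Lemmas~\ref{lem:pol} and~\ref{lem:Omega}, $\cB$ is independent of $\tau$ and $N$ is skew for $\cB$. As $N$ commutes with $E$, the pairing on the left has the same two properties. The family on $\cW$ is thus polarised, again by Lemma~\ref{lem:pol}.

The operator $N$ is bounded by $n$ for $\norm\cdot_0$, and for $\norm\cdot_2$ by~\eqref{eq:quot}. The three lines theorem, applied to $G^zNG^{-z}$, gives the same bound for $\norm\cdot_1$. The operators $\hat L$, $\hat\Lambda$ commute with $G$, so they are bounded by $n+1$ in all three norms. The $A_a$ and $J_a$ are fixed polynomials in $N$, $\hat L$ and $\hat\Lambda$.
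\end{proof}

The inclusion of $\cW$ in $\Omega$ commutes with $L$ and $N$, and raises the weight by one. This leads to a differential inequality for $G$.

\begin{Proposition}\label{prop:super}
There is a constant $C=C(n)$ such that, as quadratic forms on $\cW$ with respect to $(\cdot,\cdot)$,
\[
\cD G\leq0\qquad\text{and}\qquad\pm\nabla_\mu G\leq CG .
\]
\end{Proposition}

\begin{proof}
Let $\iota{:}\,\cW\to\Omega$ be the inclusion. Adjoints are taken with respect to $(\cdot,\cdot)$ on $\cW$ and $\scpro\cdot\cdot$ on $\Omega$. We have $[L,\iota]=[N,\iota]=0$ and $[H,\iota]=\iota$, so $\iota$ is a highest weight vector of weight one. Its partner $\jmath:=[\Lambda,\iota]=\sff\iota$ satisfies $[\Lambda,\jmath]=0$ and
\begin{equation}\label{eq:ij}
\iota^*\iota=\jmath^*\jmath=\Box,\qquad\jmath^*\iota=0 .
\end{equation}
Hence $\Pi:=\iota G\iota^*+\jmath G\jmath^*$ is an orthogonal projection in $\Omega$.

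Set $P:=[K,\iota]=[N,\jmath]$ and $Q:=[\Lambda,P]$. The two expressions for $P$ give $Q=2[N^*,\iota]+[K,\jmath]$ and $Q=-[K,\jmath]$, so $Q=[N^*,\iota]$. Since $\dot\iota=0$, we obtain
\[
\nabla_0\iota=-\tfrac12P,\qquad\nabla_1\iota=-\tfrac\I2Q,\qquad\nabla_2\iota=\tfrac12Q,\qquad\nabla_3\iota=-\tfrac\I2P .
\]
Using~\eqref{eq:NK} on both spaces, and $[N,\iota]=0$, we find
\[
\iota''-\iota'=\tfrac12[[N,N^*],\iota]+\tfrac14[K,[K,\iota]]=-\sum_a\nabla_a^2\iota .
\]
Thus $\cD\iota=0$, and~\eqref{eq:Leibniz} gives $\cD\Box=P^*P+Q^*Q$.

Now let $P_0:=\iota^*P$ and $Q_0:=\iota^*Q$. Taking the commutators of $\jmath^*\iota=0$ with $N^*$ and with $K$ yields
\[
P_0^*=\jmath^*Q,\qquad Q_0^*=-\jmath^*P .
\]
The operators $\nabla_\mu\Box$, $\mu=0,\dots,3$, are
\[
-\tfrac12(P_0+P_0^*),\qquad-\tfrac\I2(Q_0-Q_0^*),\qquad\tfrac12(Q_0+Q_0^*),\qquad-\tfrac\I2(P_0-P_0^*).
\]
It follows that
\begin{align*}
2\sum_\mu(\nabla_\mu\Box)G(\nabla_\mu\Box)&=P_0^*GP_0+Q_0GQ_0^*+Q_0^*GQ_0+P_0GP_0^*\\
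&=P^*\Pi P+Q^*\Pi Q .
\end{align*}
As $G=\Box^{-1}$ on $\cW$, we conclude that
\begin{align*}
\cD G&=-G\Big(\cD\Box-2\sum_\mu(\nabla_\mu\Box)G(\nabla_\mu\Box)\Big)G\\
&=-G\big(P^*(1-\Pi)P+Q^*(1-\Pi)Q\big)G\leq0 .
\end{align*}

For the first derivatives, note that $(Gx,x)=\norm x_2^2=\norm{Gx}^2$ and
\begin{align*}
|((\nabla_aG)x,x)|&=2|\re(Gx,A_ax)|\leq2\norm x_2\norm{A_ax}_2,\\
|(G'x,x)|&=|\re\scpro{PGx}{Gx}|\leq\norm{PGx}\,\norm{Gx}.
\end{align*}
The operator $P$ is the difference of the operators $K$ of the two families, so both lines are bounded by $C(Gx,x)$, by Lemma~\ref{lem:Omega} and Proposition~\ref{prop:W}.
\end{proof}

\section{Construction of the approximate subsolution}\label{sect:sub}

We now show that the inequalities of Proposition~\ref{prop:super} restrict the growth of $G$. The geometry plays no further role in this, so we work with bounded operators on a fixed Hilbert space $\cH$ of infinite dimension. Here $\nabla_0X=X'$ is the ordinary derivative, and $\nabla_a$, $\cD$ are defined as before. Constants $C$ depend only on the number $\beta$ in the following condition.

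\begin{Condition}\label{cond:data}
The $A_a$, $J_a$ are smooth families of skew-adjoint operators on $\cH$, for $\tau\in\RR$, that have norm at most $\beta$ and satisfy~\eqref{eq:Nahm}. Moreover, $u$ is a smooth family of non-negative operators with
\[
(\cD+2\nabla_0)u\leq0\qquad\text{and}\qquad\pm\nabla_\mu u\leq\beta u .
\]
\end{Condition}

For self-adjoint $Y$, let $s_j(Y)$ be the supremum of $\tr(\Pi Y)$ over the orthogonal projections $\Pi$ of rank $j$. Our aim is the following estimate.

\begin{Proposition}\label{prop:growth}
Assume Condition~\ref{cond:data} and let $y:=\log(u+\delta)$, with $\delta>0$. Then, for all $j\in\NN$ and $T\geq0$,
\[
s_j(y(T))\leq s_j(y(0))+Cj\log(3+T).
\]
\end{Proposition}

To prove it, we add to $y$ a corrector of size $\log T$ that turns it into a subsolution of $\cD$, up to an error of size $1/T$.

\subsection{The framework}

For a tuple $X$ of self-adjoint operators, $|X|^2$ denotes the sum of the squares of its components, and $|\nabla X|^2:=\sum_\mu|\nabla_\mu X|^2$. For triples we write
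\[
\dv X:=\sum_a\nabla_aX_a,\qquad(\curl X)_a:=\sum_{b,c}\epsilon_{abc}\nabla_bX_c .
\]
The first two lemmas hold for any bounded, smooth, skew-adjoint $A_a$ and do not use~\eqref{eq:Nahm}.

\begin{Lemma}\label{lem:max}
Let $Y$ be a $C^2$-family of self-adjoint operators and $\gamma\geq0$.
\begin{enumerate}
\item If $Y$ is bounded on $\RR$ and $\cD Y\geq\frac12Y-\gamma$, then $Y\leq2\gamma$.
\item If $\norm{Y(\tau)}=\cO(1+|\tau|)$ and $\cD Y\geq-\gamma$, then $s_j(Y(T))\leq s_j(Y(0))+j\gamma T$ for all $T\geq0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $m:=s_j(Y)$, and suppose that a smooth function $\phi$ touches $m$ from above at $\tau_0$. Choose projections $\Pi_k$ of rank $j$ with $\tr(\Pi_kY(\tau_0))\to m(\tau_0)$. We have
\[
\tr(\Pi_kY(\tau))\leq\phi(\tau),\qquad\tr\big(\Pi_k\,\E^{rA_a(\tau_0)}Y(\tau_0)\E^{-rA_a(\tau_0)}\big)\leq m(\tau_0),
\]
with equality in the limit at $\tau=\tau_0$ and $r=0$. By the Arzel\`a--Ascoli theorem, the left-hand sides converge locally in $C^2$, as functions of $\tau$ and $r$, along a subsequence. The first and second derivative tests give
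\begin{equation}\label{eq:touch}
\lim_{k\to\infty}\tr\big(\Pi_k\,\cD Y(\tau_0)\big)\leq\phi''(\tau_0)-\phi'(\tau_0).
\end{equation}

For (1), take $j=1$ and let $\tau_0$ be a maximum of $m-t\sqrt{1+\tau^2}$, with $t>0$. Then~\eqref{eq:touch} gives $\frac12m(\tau_0)-\gamma\leq2t$, and $m(\tau_0)\to\sup m$ as $t\to0$.

If (2) fails, then $m(T)-j\tilde\gamma T>m(0)$ for some $\tilde\gamma>\gamma$. For small $t>0$, the function $m-j\tilde\gamma\tau-t\E^\tau$ then has a maximum in $(0,\infty)$. At this point~\eqref{eq:touch} reads $-j\gamma\leq-j\tilde\gamma$, a contradiction.
\end{proof}

\begin{Lemma}\label{lem:solve}
Let $\xi_0$ and $\eta=(\eta_1,\eta_2,\eta_3)$ be smooth, bounded families of self-adjoint operators. The equations
\begin{equation}\label{eq:aux}
\cD X_0+X_0'-X_0=\xi_0,\qquad\cD X+\curl X-X=\eta
\end{equation}
have smooth self-adjoint solutions $X_0$ and $X=(X_1,X_2,X_3)$. These and their first derivatives are bounded by $C\sup\norm{\xi_0}$ and $C\sup\norm\eta$, respectively, and
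\begin{equation}\label{eq:energy}
\begin{aligned}
\cD(X_0^2)&\geq|\nabla X_0|^2+\tfrac12X_0^2-2\xi_0^2,\\
\cD|X|^2&\geq\tfrac12|\nabla X|^2+\tfrac12|X|^2-6|\eta|^2 .
\end{aligned}
\end{equation}
\end{Lemma}

\begin{proof}
We first check~\eqref{eq:energy} for any solution. We use~\eqref{eq:Leibniz} and the inequality $\pm\{Y_1,Y_2\}\leq tY_1^2+t^{-1}Y_2^2$ for $t>0$. They give
\[
\cD(X_0^2)=2|\nabla X_0|^2+2X_0^2+\{X_0,\xi_0-X_0'\},
\]
and the first claim follows by taking $t=\frac12$ for $\xi_0$ and $t=1$ for $X_0'$. Similarly,
\[
\cD|X|^2=2|\nabla X|^2+2|X|^2+\sum_a\{X_a,\eta_a-(\curl X)_a\}.
\]
Here we take $t=\frac16$ for $\eta$ and $t=\frac43$ for $\curl X$, and use $|\curl X|^2\leq2|\nabla X|^2$.

For a bounded solution, \eqref{eq:energy} and Lemma~\ref{lem:max}(1) bound its norm by that of the right-hand side of~\eqref{eq:aux}. If $A_a=0$, the operators in~\eqref{eq:aux} are $\nabla_0^2-1$ and $\nabla_0^2-\nabla_0-1$. They are isomorphisms from $C^2_\mathrm{b}(\RR)$ to $C_\mathrm{b}(\RR)$, with values in the self-adjoint operators, and are inverted by convolution with exponential kernels. The terms containing $A_a$ are bounded operators on $C_\mathrm{b}(\RR)$, so we obtain an a priori bound in $C^2_\mathrm{b}(\RR)$. This bound remains valid when $A_a$ is replaced by $rA_a$, uniformly for $r\in[0,1]$. Existence follows by the method of continuity, and smoothness from the equations.
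\end{proof}

We now use~\eqref{eq:Nahm}. The operator
\[
F:=\sum_a(A_a')^*A_a'
\]
measures how far the $A_a$ are from being a representation of $\mathfrak{su}(2)$. It need not be small at any $\tau$, but it has a bounded potential.

\begin{Lemma}\label{lem:Z}
The operator $Z:=-\sum_a(J_a-A_a)^2$ satisfies $\cD Z=6F$.
\end{Lemma}

\begin{proof}
Set $\tilde A_a:=J_a-A_a$. By~\eqref{eq:Nahm}, $[\tilde A_b,\tilde A_c]=\tilde A_a+\tilde A_a'$ for cyclic $(a,b,c)$. Let $\tilde\cD$ be defined like $\cD$, with $\tilde A_a$ in place of $A_a$. The operator $Z$ commutes with all $J_a$, and $[J_a,\tilde A_a]=0$, so $\cD Z=\tilde\cD Z$. Differentiating the equation for $\tilde A_a$ gives
\[
\tilde A_a''+\tilde A_a'=[[\tilde A_c,\tilde A_a],\tilde A_c]+[\tilde A_b,[\tilde A_a,\tilde A_b]]-2[\tilde A_b,\tilde A_c],
\]
that is, $\tilde\cD\tilde A_a=-2\tilde A_a-4\tilde A_a'$. By~\eqref{eq:Leibniz},
\begin{align*}
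-\tilde\cD Z&=\sum_a\Big(-4\tilde A_a^2-4\{\tilde A_a,\tilde A_a'\}+2(\tilde A_a')^2+4(\tilde A_a+\tilde A_a')^2\Big)\\
&=6\sum_a(\tilde A_a')^2=-6F .\qedhere
\end{align*}
\end{proof}

The next lemma is the main step. It says that a divergence can be cancelled by $\cD$ of a bounded corrector, up to an arbitrarily small quadratic error.

\begin{Lemma}\label{lem:corrector}
Let $\xi=(\xi_0,\dots,\xi_3)$ be smooth families of self-adjoint operators of norm at most $\beta$, and let $0<t\leq1$. There is a smooth self-adjoint family $\Theta$ with $\norm\Theta\leq C/t$ and
\[
\sum_\mu\nabla_\mu\xi_\mu+\cD\Theta\geq-t|\xi|^2 .
\]
\end{Lemma}

\begin{proof}
Let $\varphi_a:=\ad A_a'=[\nabla_0,\nabla_a]$, and sum over repeated Latin indices. Equation~\eqref{eq:Nahm}, its derivative and the Jacobi identity give
\[
[\nabla_a,\nabla_b]=\epsilon_{abc}(\nabla_c-\varphi_c),\qquad\varphi_a'-\varphi_a=-\epsilon_{abc}[\nabla_b,\varphi_c],\qquad[\nabla_a,\varphi_a]=0 .
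\]
Hence
\begin{align*}
[\nabla_0^2-\nabla_0,\nabla_a]&=2\varphi_a\nabla_0-\epsilon_{abc}[\nabla_b,\varphi_c],\\
[\nabla_b\nabla_b,\nabla_a]&=\epsilon_{abc}\big([\nabla_b,\varphi_c]+2\varphi_c\nabla_b\big).
\end{align*}
The terms without derivatives cancel, and we obtain
\begin{equation}\label{eq:Bochner}
\begin{gathered}
[\cD,\nabla_a]=2\varphi_a\nabla_0+2\epsilon_{abc}\varphi_c\nabla_b,\qquad[\nabla_0,\cD]=2\varphi_a\nabla_a,\\
\dv\curl X=\dv X-\varphi_aX_a .
\end{gathered}
\end{equation}

Let $X_0$ solve the first equation of~\eqref{eq:aux}. Differentiating this equation yields
\[
\xi_0'=\cD(X_0'+X_0)+2\varphi_a\nabla_aX_0-\nabla_a\nabla_aX_0 .
\]
Next, let $X$ solve the second equation of~\eqref{eq:aux} with $\eta_a:=\xi_a-\nabla_aX_0$. Taking the divergence and using~\eqref{eq:Bochner}, we get
\[
\dv\eta=\cD(\dv X)-[\cD,\nabla_a]X_a-\varphi_aX_a .
\]
Adding the two identities gives
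\[
\sum_\mu\nabla_\mu\xi_\mu=\cD\Theta_0+R,\qquad\Theta_0:=X_0+X_0'+\dv X,
\]
where $\norm{\Theta_0}\leq C$. The remainder $R$ is a universal linear combination of commutators $[A_c',Y]$, in which $Y$ is a component of $X$, $\nabla X$ or $\nabla X_0$. Since $A_c'$ is skew-adjoint and $Y$ is self-adjoint, $\pm[A_c',Y]\leq rY^2+r^{-1}F$ for every $r>0$. Therefore
\[
R\geq-rS-Cr^{-1}F,\qquad S:=|X|^2+|\nabla X|^2+|\nabla X_0|^2 .
\]
From~\eqref{eq:energy} and $|\eta|^2\leq2\sum_a\xi_a^2+2|\nabla X_0|^2$ we have
\[
\cD\big(|X|^2+13X_0^2\big)\geq\tfrac12S-26|\xi|^2 .
\]
In view of Lemma~\ref{lem:Z}, the claim holds with $r=t/52$ and
\[
\Theta:=-\Theta_0+2r\big(|X|^2+13X_0^2\big)+Cr^{-1}Z .\qedhere
\]
\end{proof}

For a scalar function $u$, the quantity $-(\cD+2\nabla_0)\log u$ would dominate $|\nabla\log u|^2$. For operators we have the following substitute.

\begin{Lemma}\label{lem:log}
Let $y$ be as in Proposition~\ref{prop:growth}. Then $\norm{\nabla_\mu y}\leq\beta$ and, for every $\ell\geq1$,
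\[
|\nabla y|^2\leq-\ell\,(\cD+2\nabla_0)y+8\beta^2\E^{-\ell}.
\]
\end{Lemma}

\begin{proof}
The operator $v:=u+\delta$ is invertible and satisfies the same inequalities as $u$. With $R_r:=(v+r)^{-1}$ we have $y=\int_0^\infty((1+r)^{-1}-R_r)\,\dd r$, so
\[
\nabla_\mu y=\int_0^\infty R_r(\nabla_\mu v)R_r\,\dd r .
\]
As $\int_0^\infty R_rvR_r\,\dd r=1$, this gives the first claim. Differentiating once more and using $(\cD+2\nabla_0)v\leq0$, we find
\begin{equation}\label{eq:Gamma}
(\cD+2\nabla_0)y\leq-2\sum_\mu\Gamma_\mu,\qquad\Gamma_\mu:=\int_0^\infty R_r(\nabla_\mu v)R_r(\nabla_\mu v)R_r\,\dd r .
\end{equation}
Let $\chi_r$ be the spectral projection of $v$ to $\{s:r\leq(\E^\ell-1)s\}$. By the functional calculus,
\[
\int_0^\infty R_r\chi_r\,\dd r=\ell,\qquad\int_0^\infty vR_r^2(1-\chi_r)\,\dd r=\E^{-\ell}.
\]
For unit vectors $p,q\in\cH$, write
\begin{align*}
\scpro{(\nabla_\mu y)p}{q}={}&\int_0^\infty\scpro{R_r^{1/2}(\nabla_\mu v)R_rp}{R_r^{1/2}\chi_rq}\,\dd r\\
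&+\int_0^\infty\scpro{(\nabla_\mu v)R_rp}{R_r(1-\chi_r)q}\,\dd r .
\end{align*}
By the Cauchy--Schwarz inequality, the first integral is at most $(\ell\scpro{\Gamma_\mu p}{p})^{1/2}$ in modulus. Since $\norm{v^{-1/2}(\nabla_\mu v)v^{-1/2}}\leq\beta$, the second is at most $\beta\E^{-\ell/2}$. Thus $(\nabla_\mu y)^2\leq2\ell\,\Gamma_\mu+2\beta^2\E^{-\ell}$, and we conclude by summing over $\mu$ and using~\eqref{eq:Gamma}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

We first combine the lemmas to obtain the growth estimate, and then apply it to the Green operator.

\begin{proof}[Proof of Proposition~\ref{prop:growth}]
Set $\ell:=\log(3+T)$. By the definition of $\cD$ and Lemma~\ref{lem:log},
\[
\cD y=2\sum_\mu\nabla_\mu^2y-(\cD+2\nabla_0)y\geq2\sum_\mu\nabla_\mu^2y+\ell^{-1}|\nabla y|^2-8\beta^2\E^{-\ell}.
\]
Lemma~\ref{lem:corrector}, with $\xi=\nabla y$ and $t=(2\ell)^{-1}$, provides $\Theta$ with $\norm\Theta\leq C\ell$ and
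\[
\cD(y+2\Theta)\geq-\frac{8\beta^2}{3+T}.
\]
Since $\norm{y'}\leq\beta$, the family $y+2\Theta$ grows at most linearly and Lemma~\ref{lem:max}(2) applies. Adding $2\Theta$ changes $s_j$ by at most $2j\norm\Theta$, so
\[
s_j(y(T))\leq s_j(y(0))+j\big(4\sup\norm\Theta+8\beta^2\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Denote by $\mu_1(\omega)\leq\mu_2(\omega)\leq\dots$ the eigenvalues of $\Box|_\cW$ for a K\"ahler form $\omega$. We apply Section~\ref{sect:lef} to $\omega_\tau=\omega_++\E^\tau\omega_-$.

For each $\tau$, the norm of $(\cdot,\cdot)$ is equivalent to the $W^{-1}$-norm on $\cW$. Let $\cH$ be the closure of $\cW$ in $W^{-1}$, with the scalar product at $\tau=0$. The operators $A_a$, $J_a$, $K$ and $G$ of the family $\cW$ extend to smooth families of bounded operators on $\cH$. The solution of $\dot U=\frac12KU$, $U(0)=1$, is unitary from the scalar product at $0$ to that at $\tau$, and conjugation by $U$ turns $\nabla_0$ into the ordinary derivative.

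After this conjugation, set $u:=\E^{-\tau}G$. Then $(\cD+2\nabla_0)u=\E^{-\tau}\cD G$. By Lemma~\ref{lem:Nahm} and Propositions~\ref{prop:W} and~\ref{prop:super}, which extend to $\cH$ by density, Condition~\ref{cond:data} holds with $\beta=\beta(n)$. The operator $u(\tau)$ is compact, with eigenvalues $(\E^\tau\mu_i(\omega_\tau))^{-1}$. Taking $T=\log\kappa$ in Proposition~\ref{prop:growth} and letting $\delta\to0$, we obtain
\begin{equation}\label{eq:products}
\prod_{i=1}^j\mu_i\big(\omega_-+\kappa^{-1}\omega_+\big)\geq(3+\log\kappa)^{-Cj}\prod_{i=1}^j\mu_i(\omega_++\omega_-).
\end{equation}
Here we used that $\mu_i(t\omega)=t^{-1}\mu_i(\omega)$.

The two metrics in~\eqref{eq:products} lie between $\omega_-$ and $2\omega_-$, and between $\omega_+$ and $2\omega_+$, respectively. Such a change of metric alters the squared $L^2$-norm of a form by a factor of at most $2^n$. The $\mu_i^2$ are the min-max values of $\norm x^2/\norm{Gx}^2$ on $\cW$, so by~\eqref{eq:quot} each $\mu_i$ changes by a factor of at most $2^n$. After increasing $C$, this proves the inequality of the theorem with $\mu_i$ in place of $\lambda_i$.

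Finally, the $\lambda_i$ are the numbers $2\mu_i$, each repeated four times. The theorem therefore holds if $j$ is a multiple of four. The logarithms of both sides are affine in $j$ between consecutive multiples of four, so it holds for all $j$.
\end{proof}

It remains to deduce the corollaries.

\begin{proof}[Proof of Corollary~\ref{cor:adiabatic}]
Choose $k$ with $\theta\leq k\omega$, and apply Theorem~\ref{thm:main} to $\omega_-=\eps^2\omega^\eps$ and $\omega_+=(k+1)\omega$, with $\kappa=(k+1)\eps^{-2}$. By Weyl's law, $\lambda_i(\omega_+)\geq c\,i^{1/n}$ for some $c>0$. The lower bound follows, because $\lambda_j(\omega_-)$ is at least the geometric mean of $\lambda_1(\omega_-),\dots,\lambda_j(\omega_-)$ and $(j!)^{1/j}\geq j/\E$.

For the upper bound, let $m\geq1$ be the maximal rank of $\dd\pi$. The normalised volume form of $\omega^\eps$ converges uniformly to a multiple of $\theta^m\wedge\omega^{n-m}$, which is positive on a dense open set. Choose $j+1$ smooth functions on $B$ with disjoint compact supports, none of which vanishes identically on $\pi(M)$. The map $\pi$ is $\eps$-Lipschitz for $\omega^\eps$, so their pull-backs have Rayleigh quotients $\cO(\eps^2)$. The min-max principle for functions gives $\lambda_j(\omega^\eps)\leq C_j\eps^2$.
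\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:foliation}]
Let $\theta$ be the given form. It is closed, so it defines a holonomy invariant transverse metric and $\cF$ is a Riemannian foliation. Write the metric of $\omega$ as $g_\perp+g_\cF$. By~\cite[Thm.~A]{AK}, the dimension of $E_2$ is the number of eigenvalues of the Hodge Laplacian of $\eps^{-2}g_\perp+g_\cF$, including zero, that are $\cO(\eps^4)$. This metric is quasi-isometric to that of $\omega^\eps$, uniformly in $\eps$, so their eigenvalues agree up to bounded factors~\cite{Dodziuk}. By Corollary~\ref{cor:adiabatic}, only the zero eigenvalues are $\cO(\eps^4)$. Hence $\dim E_2=\dim H^*(M)=\dim E_\infty$.
\end{proof}

\end{document}
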